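# A Paced Exponentiated Subgradient Algorithm for Online Optimization under the Random Permutation Model with Adversarial Requests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near-optimal algorithms for online resource allocation rely on all requests arriving in random order. We consider concave utilities and $m$ budgets in the Byzantine model, where only an unknown subset of the requests arrives at random times and an adversary inserts any number of others. The benchmark is the optimum over the random requests, with the most valuable one deleted. We give an algorithm with competitive ratio $1-O(\sqrt{\gamma\log 2m})$, where $\gamma$ is the bid-to-budget ratio. This is the best possible order even when nothing is inserted. The algorithm needs no estimate of the optimum, and its guarantee does not depend on the number of requests. One ingredient is a general method for dispensing with knowledge of the optimal value. It also gives a constant competitive ratio for the single-item Byzantine secretary problem, for which the best previous ratio was $\Omega(1/\log^* n)$.

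## 1 Introduction

Online resource allocation admits no useful guarantee in the worst case, but it is nearly as easy as offline allocation when bids are small and requests arrive in random order. The algorithms behind this fact treat the early requests as a sample, from which they estimate the optimal value or the dual variables. One planted request of enormous value can ruin such an estimate.

This paper asks how much of the random order is needed. We show that it is enough for some subset of the requests to arrive at random times. The algorithm cannot tell which requests these are, and they may be a vanishing fraction of the input. It nevertheless competes with their optimum at the ratio that is optimal when all other requests are absent. Section 1.1 defines the model.

### 1.1 Problem formulation

For a finite set $S$ of requests, consider

$$
\text{maximize}\quad \sum_{j\in S} f_j(x_j)+\psi\Big(\sum_{j\in S}A_jx_j\Big), \tag{P}
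$$

where $\psi(u)=0$ if $u\le b$ and $\psi(u)=-\infty$ otherwise. The budgets $b\in\mathbb R^m_{++}$ are known and the matrices $A_j$ are nonnegative. Each $f_j$ is concave and upper semicontinuous, has bounded superlevel sets and a domain in the nonnegative orthant, and satisfies $f_j(0)=0$. We are given a *bid-to-budget ratio* $\gamma\le1$ such that $(A_jx)_i\le\gamma b_i$ whenever $f_j(x)\ge0$.

Put $B=1/\gamma$ and measure resource $i$ in units of $\gamma b_i$. Request $j$ then becomes a compact set of options $O_j\subset\mathbb R_+\times[0,1]^m$ containing $(0,0)$. An option $(v,a)$ yields value $v$ and consumes the vector $a$. The optimal value of (P) is

$$
V(S)=\max\Big\{\sum_{j\in S}v_j:\ (v_j,a_j)\in\operatorname{conv}O_j,\ \sum_{j\in S}a_j\le B\mathbf 1\Big\}.
$$

We never use convexity of $O_j$, so indivisible requests are allowed. An online algorithm must choose an option for each request when it arrives, and it may never exceed a budget. We distinguish two arrival models.

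1. **Random permutation.** Every request arrives at an independent uniform time in $[0,1]$. An algorithm that is given a random order of $n$ requests and knows $n$ can generate these times itself.
2. **Byzantine** [BGSZ20]. An adversary chooses the requests and a subset $G$ of *regular* ones. It fixes arrival times in $[0,1]$ for all other requests, which we call *injected*, and an order for breaking ties. Each $j\in G$ then receives an independent uniform time $t_j$. The algorithm sees the arrival times but not $G$. It keeps the value of everything it accepts.

As is standard in the second model, let $j_0\in G$ maximize $V(\{j\})$ and take the benchmark

$$
P^*=V(G\setminus\{j_0\}).
$$

The competitive ratio is the infimum of $\mathbb E[\text{value collected}]/P^*$ over instances with $P^*>0$. If no regular request is worth more than $\gamma V(G)$, then $P^*\ge(1-\gamma)V(G)$.

### 1.2 Related work

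For linear programs under random permutation, a ratio of $1-\epsilon$ requires $\gamma=O(\epsilon^2/\log m)$ [AWY14]. For $m=1$ the right condition is $\gamma=O(\epsilon^2)$ [Kle05]. Kesselheim et al. [KRTV14] attain these bounds by solving a linear program at every step.

Devanur et al. [DJSW11] used exponential weights for stochastic inputs, and such algorithms were analyzed under random permutation in [ESF14, AD15, GM16]. Our starting point is the exponentiated subgradient algorithm of Eghbali, Swenson and Fazel [ESF14]. It achieves $1-O(\epsilon)$ for (P) when $\gamma=O(\epsilon^2/\log(m/\epsilon))$ and no request is worth more than a $\gamma$ fraction of the optimum. Faw, Singla and Wang [FSW26] transfer random-order guarantees to adversarial orders when a sample is supplied in advance. No sample is available here.

Bradac et al. [BGSZ20] introduced the Byzantine model. For $n$ requests and one item, they obtained the ratio $\Omega(1/(\log^*n)^2)$. For a knapsack, they obtained $1-\epsilon$ when the capacity is polynomial in $\log n$ and $1/\epsilon$. Argue et al. [AGMS22] improved the first ratio to $\Omega(1/\log^*n)$, and gave a constant ratio for packing programs with budgets polylogarithmic in $n$ and $m$. Ghuge, Singla and Wang [GSW25] reached $1-\epsilon$ for packing by means of exponential prices. To our knowledge, each of these packing guarantees either takes an estimate of the optimum as input or requires budgets that grow with $n$, and no constant ratio was known for one item. A related model, in which the adversary controls a limited number of time windows, is studied in [KM20].

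We use three ideas from earlier work. The exponential weights on the resources come from [DJSW11]. Splitting value into payments and surplus is standard for posted prices [FGL15, GSW25]. That a very large injected request pays for an unlikely attempt to catch it was observed in [BGSZ20].

### 1.3 Our results

Our main result, Theorem 2, is an algorithm for (P) in the Byzantine model with competitive ratio

$$
1-O\big(\sqrt{\gamma(1+\ln m)}\big).
$$

Its only inputs are $b$ and $\gamma$. The order of the loss is optimal even without injected requests, by the lower bound of [AWY14]. Those instances have values between 1 and 4 and optimum $\Omega(B)$, so deleting $j_0$ does not affect the bound.

Theorem 1 is a general reduction, which is also used in the proof of Theorem 2. Suppose that an algorithm, when told a number $\theta$, collects $\theta/c$ in expectation from every sequence whose optimum is at least $\theta$, in any order. Then the Byzantine problem has competitive ratio $\Omega(1/c)$, with no estimate of the optimum.

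Both results concern the adversary of Section 1.1, which commits before the regular times are drawn. We have not optimized the constants, and they are large.

### 1.4 Applications and special cases

Theorem 2 covers online linear programming, AdWords and weighted $b$-matching with small bids, with integral decisions. Theorem 1 needs no assumption on the size of the bids. Combined with standard threshold rules, it gives the following ratios.

1. **One item, or $r$ items with a monotone submodular value: $\Omega(1)$.** Accept an item whose marginal value is at least $\theta/(2r)$, until $r$ items are chosen. Either $r$ items are chosen, or the optimal set adds at most $\theta/2$ to our set. Thus $c=2$.
2. **Unit knapsack: $\Omega(1)$.** With probability $1/2$, take the first item worth at least $\theta/2$. Otherwise take each item that fits and has size at most $1/2$ and density at least $\theta/4$. If no item is worth $\theta/2$, the optimal items of this kind are worth at least $\theta/4$ in total. The second rule then takes all of them or fills half the knapsack. Thus $c=16$.
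3. **A matroid of rank $r$: $\Omega(1/\log 2r)$.** Draw $i$ uniformly from $\{0,\dots,\lceil\log_2 2r\rceil\}$ and greedily accept items worth at least $2^{-i}\theta$, as in [BIK07]. The values obtained for the different $i$ sum to at least $\theta/4$. Thus $c=O(\log 2r)$.

## 2 Preliminaries

We write $z_+=\max\{z,0\}$, and $|\mathcal T|$ for the Lebesgue measure of a set of times. All constants hidden in $O(\cdot)$ are absolute. We use the following standard bound.

**Proposition 1.** *Let $Z$ be a sum of independent random variables in $[0,1]$, with $\mathbb EZ\le M$. For $\xi>0$, $\ \mathbb E e^{\xi Z}\le\exp((e^\xi-1)M)$.*

The next identity says that a regular request that has not yet arrived does so at rate $1/(1-t)$.

**Proposition 2.** *Let $j\in G$, and let $Z(t)\ge0$ be determined by the arrivals before time $t$. Then*

$$
\mathbb E Z(t_j)=\mathbb E\int_0^1\frac{Z(t)\,\mathbf 1\{t_j\ge t\}}{1-t}\,dt .
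$$

*Proof.* On $\{t_j\ge t\}$, $Z(t)$ equals its value $Z^\circ(t)$ in the run from which $j$ is withheld. Since $Z^\circ$ is independent of $t_j$, both sides equal $\int_0^1\mathbb EZ^\circ(t)\,dt$. ∎

## 3 A selection problem

We begin with the problem of finding the right scale, which is already present when one item is to be selected. Let $U$ be a monotone subadditive function on sets of requests, with $U(\varnothing)=0$, that can be evaluated on requests already seen.

A *$c$-threshold family* for $U$ consists of online algorithms $\mathcal A_\theta$, $\theta>0$, that are always feasible and collect nonnegative value. We require $\mathcal A_\theta$ to collect at least $\theta/c$ in expectation from every fixed sequence $S$ with $U(S)\ge\theta$. For one item, $U(S)$ is the largest value in $S$, the rule $\mathcal A_\theta$ accepts the first value that is at least $\theta$, and $c=1$.

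> **Algorithm 1**
>
> 1. Draw an integer $k\ge1$ with probability $2^{-k}$. Independently, draw $D\in\mathbb Z$ with probability proportional to $2^{-|D|/2}$.
> 2. Reject everything up to time $2^{-k}$. Let $M$ be the value of $U$ on the requests that arrive in $I_k=(2^{-k-1},2^{-k}]$.
> 3. If $M>0$, run $\mathcal A_\theta$ with $\theta=2^DM$ on the remaining requests.

The adversary can spoil the window $I_k$ by placing in it a value far above everything that follows. To spoil all windows, it must use values that grow rapidly with $k$. Since the input is finite, this growth stops somewhere. At that point the reward outweighs the small probability of choosing the window.

**Lemma 1.** *Let $H\subseteq G$ have $h=U(H)>0$, and condition on the times of all requests outside $H$. Let $F_k$ be the value of $U$ on the requests outside $H$ that arrive after time $2^{-k}$. If $k_0\ge1$ and $F_{k_0}\ge h/6$, then Algorithm 1 has conditional expected value at least*

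$$
\frac{2^{-5k_0/2}\sqrt{hF_{k_0}}}{400\,c}.
$$

*Proof.* The sequence $F_k$ is nondecreasing and bounded, so some $k\ge k_0$ maximizes $32^{-k}F_k$. For this $k$ we have $F_{k+1}\le32F_k$ and $F_k\ge h/6$. Put $\delta=2^{-k-1}$. The algorithm draws this $k$ with probability $2\delta$.

Divide $(0,1]$ into $1/\delta$ intervals of length $\delta$, one of which is $I_k$. By subadditivity, the requests of $H$ in at least one interval have $U$-value at least $\delta h$. By symmetry, $I_k$ is such an interval with probability at least $\delta$. On this event,

$$
\delta h\le M\le F_{k+1}+h\le38F_k .
$$

Consider the integer $D$ with $F_k/2<2^DM\le F_k$. It satisfies $2^D\le F_k/(\delta h)$ and $2^{-D}<76$. Since $F_k/(\delta h)\ge2/3$, we get $2^{|D|}\le114F_k/(\delta h)$. Moreover $\sum_{D\in\mathbb Z}2^{-|D|/2}<6$. Hence this $D$ is drawn with probability at least $\frac1{65}\sqrt{\delta h/F_k}$.

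The remaining requests have $U$-value at least $F_k\ge\theta$, so $\mathcal A_\theta$ collects at least $F_k/(2c)$ in expectation. The expected value of Algorithm 1 is therefore at least

$$
2\delta\cdot\delta\cdot\frac1{65}\sqrt{\frac{\delta h}{F_k}}\cdot\frac{F_k}{2c}
=\frac{\delta^{5/2}\sqrt{hF_k}}{65c}
\ge\frac{\sqrt{h\,32^{-k}F_k}}{400c}
\ge\frac{\sqrt{h\,32^{-k_0}F_{k_0}}}{400c}. \qquad ∎
$$

**Theorem 1.** *Let $j_0\in G$ maximize $U(\{j\})$. Given a $c$-threshold family, Algorithm 1 collects at least $U(G\setminus\{j_0\})/(20000\,c)$ in expectation. In particular, the single-item Byzantine secretary problem has a constant competitive ratio.*

*Proof.* Write $P=U(G\setminus\{j_0\})$ and assume $P>0$. We first find disjoint sets $H,H'\subseteq G$ with

$$
P/3\le U(H)\le P,\qquad U(H')\ge P/3 .
$$

If some regular $j\ne j_0$ has $U(\{j\})\ge P/3$, take $H=\{j\}$ and $H'=\{j_0\}$. Otherwise let $H$ be a minimal subset of $G\setminus\{j_0\}$ with $U(H)\ge P/3$. Then $U(H)\le2P/3$ by subadditivity, and we may take $H'=G\setminus H$.

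By subadditivity and symmetry, with probability at least $1/2$ the part of $H'$ arriving after time $1/2$ has $U$-value at least $P/6$. In that case $F_1\ge P/6\ge U(H)/6$. Lemma 1 with $k_0=1$ gives expected value at least

$$
\frac12\cdot\frac{2^{-5/2}\sqrt{P^2/18}}{400c}=\frac{P}{19200c}. \qquad ∎
$$

## 4 General problem

We return to (P). From now on, $U(S)$ is defined like $V(S)$, but with the $m$ constraints replaced by their sum $\sum_j\|a_j\|_1\le mB$. Restricting a solution to a subset shows that $U$ is subadditive, and $U$ is clearly monotone. Scaling a solution by $1/m$ gives

$$
V(S)\le U(S)\le mV(S).
$$

**Lemma 2.** *If $B\ge2$, there is a $4m$-threshold family for $U$ that respects all $m$ budgets.*

*Proof.* Put $\lambda=\theta/(2mB)$. While every resource has at least one unit left, choose an option maximizing $v-\lambda\|a\|_1$. Every chosen option has $v\ge\lambda\|a\|_1$. If the rule stops, it has consumed more than $B/2$ of some resource and so has collected at least $\theta/(4m)$. If it never stops, it collects at least $U(S)-\lambda mB\ge\theta/2$. ∎

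We now define the parameters of the main algorithm:

$$
\ell=1+\ln m,\qquad \epsilon=\sqrt{\gamma\ell},\qquad \sigma=\epsilon B,\qquad \kappa=30\ell,\qquad R=(m/\epsilon)^9,
$$

$$
\varphi(s)=\big((\sigma/s)^\kappa-1\big)_+\quad(s>0).
$$

Thus $B=\ell/\epsilon^2$ and $\sigma=\ell/\epsilon$. We assume $\epsilon\le10^{-5}$, since Theorem 2 is otherwise vacuous for a large enough constant. Let $\tau=2^{-k_0}$ satisfy $\epsilon\le\tau<2\epsilon$.

> **Algorithm 2 (paced exponentiated subgradient algorithm)**
>
> With probability $\epsilon$, run Algorithm 1 with the family of Lemma 2. Otherwise reject everything up to time $\tau$, and set $u=0\in\mathbb R^m$, $W=0$ and $S=\varnothing$. When request $j$ arrives at a time $t>\tau$:
>
> 1. Compute the weights and the *savings*
> $$y_i=\frac{e^{\epsilon u_i}}{\sum_{i'}e^{\epsilon u_{i'}}},\qquad s=Bt-\frac1\epsilon\ln\sum_ie^{\epsilon u_i}.$$
> 2. Compute the *scale* $\theta=W+U(S)/R$ and the *price level* $\mu=\theta\,\varphi(s)$.
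> 3. If $s<4\kappa$, reject $j$. Otherwise *serve* it: choose $(v_j,a_j)\in O_j$ maximizing $v-\frac\mu B\,y^\top a$, add $a_j$ to $u$, and add $v_j$ to $W$.
> 4. Add $j$ to $S$.

Consider the second branch. We write $s(t),y(t),\theta(t),\mu(t)$ for the values determined at time $t$ by the earlier arrivals, and $s_j,y_j,\theta_j,\mu_j$ for the values used on request $j$. The scale $\theta$ never decreases. The savings start at $B\tau-(\ln m)/\epsilon>0$ and grow at rate $B$ between arrivals.

Serving $j$ lowers the savings by $\Delta_j=\epsilon^{-1}\ln\sum_iy_{j,i}e^{\epsilon a_{j,i}}$. Since $e^{\epsilon z}\le1+\epsilon(1+\epsilon)z$ on $[0,1]$,

$$
0\le\Delta_j\le(1+\epsilon)\,y_j^\top a_j\le2. \tag{1}
$$

Requests are served only when $s\ge4\kappa$, so $s$ stays positive. Consequently

$$
\max_iu_i\le Bt-s<B,\qquad \sum_j\Delta_j\le B. \tag{2}
$$

In particular, the algorithm is always feasible.

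**Theorem 2.** *There is an absolute constant $C$ such that, on every instance in the Byzantine model, Algorithm 2 collects expected value at least $(1-C\epsilon)P^*$, where $\epsilon=\sqrt{\gamma(1+\ln m)}$.*

**Remark.** Under the assumption of [ESF14] that no regular request is worth more than $\gamma V(G)$, the guarantee becomes $(1-O(\epsilon))V(G)$. That theorem therefore survives arbitrary injections, with $\log(m/\epsilon)$ replaced by $1+\ln m$.

*Proof.* We give the main steps here. Three estimates are proved in Appendix A.

**Step 1: very large values.** Suppose that $U(\{j_0\})\ge RP^*/3$, or that the injected requests after time $\tau$ have $U$-value at least $RP^*/3$. Apply Lemma 1 with $H=G\setminus\{j_0\}$, so that $P^*\le h\le mP^*$. With probability at least $1-\tau\ge1/2$, we have $F_{k_0}\ge RP^*/3\ge h/6$. The first branch alone then contributes at least

$$
\epsilon\cdot\frac12\cdot\frac{\epsilon^{5/2}P^*\sqrt{R/3}}{1600m}\ \ge\ \frac{P^*}{6000\,\epsilon}\ \ge\ P^* .
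$$

We may therefore assume that neither condition holds. By subadditivity, $U(S)\le2RP^*/3+mP^*\le RP^*$ at all times. For the rest of the proof we condition on the second branch, and $W$ denotes the final value collected. Then

$$
\theta(t)\le W+P^*\qquad\text{for all }t. \tag{3}
$$

**Step 2: a reference solution.** Take an optimal solution $(v_j^*,a_j^*)$ for $V(G\setminus\{j_0\})$. Give $j_0$ its most valuable option, but record its value as $v^*_{j_0}=\bar v:=\min\{V(\{j_0\}),P^*\}$. With $Q=\sum_{j\in G}v_j^*$, we have

$$
Q=P^*+\bar v\le2P^*,\qquad v_j^*\le\bar v\ \ (j\in G),\qquad \sum_{j\in G}a_j^*\le(B+1)\mathbf 1 .
$$

Let $T$ be the first time at which the regular requests arriving in $(\tau,T]$ have total reference value at least $\epsilon Q$. Put $T=1$ if there is no such time. The requests up to time $\tau$ have expected reference value $\tau Q\le2\epsilon Q$, and the request at time $T$ has reference value at most $\bar v$. Hence

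$$
\mathbb E\sum_{j\in G:\,t_j\le T}v_j^*\le3\epsilon Q+\bar v. \tag{4}
$$

After time $T$, scaling the reference options by $B/(B+1)$ shows that $U(S)\ge\epsilon Q/2$. Thus $\theta\ge\epsilon Q/(2R)$. Also $\sigma/(4\kappa)=1/(120\epsilon)\ge\epsilon^{-1/2}$, which gives

$$
\varphi(4\kappa)\ge\epsilon^{-15\ell}-1\ge(m/\epsilon)^{15}-1\ge2BR/\epsilon .
$$

Therefore

$$
t>T\ \text{ and }\ s(t)<4\kappa\quad\Longrightarrow\quad\mu(t)\ge BQ. \tag{5}
$$

**Step 3: payments and surplus.** For a served request, define the *payment* $\rho_j=\mu_jy_j^\top a_j/B$ and the *surplus* $\pi_j=v_j-\rho_j$. Both are nonnegative, because $(0,0)$ is an option. Set both to zero for a rejected request. With $\rho=\sum_j\rho_j$, we have $W=\rho+\sum_j\pi_j$.

Call $j\in G$ *light* if $v_j^*\le\epsilon Q$, and *heavy* otherwise. Define

$$
d_j(t)=\begin{cases}
\mu(t)\,y(t)^\top a_j^*/B & \text{if $j$ is light and }\mu(t)<4Q,\\
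v_j^* & \text{if $j$ is light and }\mu(t)\ge4Q,\\
\min\{v_j^*,\ \mu(t)/B\} & \text{if $j$ is heavy.}
\end{cases}
$$

For every $j\in G$ with $t_j>T$,

$$
\pi_j\ge v_j^*-d_j(t_j). \tag{6}
$$

Indeed, if $j$ is rejected, then (5) gives $d_j(t_j)=v_j^*$. If $j$ is served, then $\pi_j\ge(v_j^*-\mu_jy_j^\top a_j^*/B)_+$, because a linear function has the same maximum on $O_j$ and on its convex hull. Together with $y_j^\top a_j^*\le1$, this gives (6).

**Step 4: discounting unusual times.** Let $J(t)=\{j\in G:t_j\ge t\}$ be the set of regular requests still to come. Put $\omega_j=\min\{1,v_j^*/(\epsilon Q)\}$, so that $\sum_{j\in G}\omega_j\le1/\epsilon$. Define

$$
Y(t)=\max_i\frac{\sum_{j\in J(t)}a_{j,i}^*}{(1-t)B},\qquad
\zeta(t)=\frac{\mathbf 1\big\{\sum_{j\in J(t)}\omega_j\le4(1-t)/\epsilon\big\}}{\max\{1,Y(t)\}} .
$$

The discount $\zeta(t)$ lies in $[0,1]$ and is determined by the arrivals before $t$. Appendix A proves that

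$$
\mathbb E\sum_{j\text{ light},\ t_j>T}\zeta(t_j)d_j(t_j)\le\mathbb E\rho+O(\epsilon)(Q+\mathbb EW), \tag{7}
$$

$$
\mathbb E\sum_{j\text{ heavy},\ t_j>T}\zeta(t_j)d_j(t_j)\le O(\epsilon)(Q+\mathbb EW), \tag{8}
$$

$$
\mathbb E\,[1-\zeta(t_j)]\le12\epsilon\qquad(j\in G). \tag{9}
$$

Since $\pi_j\ge\zeta(t_j)\pi_j\ge0$, inequality (6) gives

$$
W\ge\rho+\sum_{j\in G:\,t_j>T}\zeta(t_j)\big(v_j^*-d_j(t_j)\big).
$$

Take expectations and apply (4), (7), (8) and (9). The payments cancel, leaving

$$
\mathbb EW\ge Q-\bar v-O(\epsilon)(Q+\mathbb EW).
$$

Now $Q-\bar v=P^*$ and $Q\le2P^*$, so $\mathbb EW\ge(1-O(\epsilon))P^*$. The second branch is taken with probability $1-\epsilon$, which completes the proof. ∎

### 4.1 Connection with subgradient methods

The second branch of Algorithm 2 responds to each request with the dual vector $(\mu/B)y$. Its direction follows an exponentiated subgradient step on the simplex, namely $y_i\leftarrow y_ie^{\epsilon a_{j,i}}$ followed by normalization. This part is as in [DJSW11, ESF14].

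The difference lies in the length $\mu/B$. In [ESF14], the length depends on an estimate of the optimum computed from past requests. Here it is a barrier function of the savings, multiplied by a scale $\theta$. Outside the case handled by Step 1, the adversary can push $\theta$ far above $P^*$ only by handing the algorithm that much value. This is why errors of size $O(\epsilon)\theta$ can be charged to $W$.

The algorithm solves no program with $m$ constraints. By Lagrangian duality,

$$
U(S)=\min_{\lambda\ge0}\Big\{\lambda mB+\sum_{j\in S}\max_{(v,a)\in O_j}\big(v-\lambda\|a\|_1\big)\Big\},
$$

which is a convex problem in one variable.

## Appendix A: Details for the proof of Theorem 2

### A.1 Time spent at high prices

Everything in this subsection holds for each fixed outcome of the arrival times, and sums run over served requests. Put

$$
\mathcal T(L)=\{t\in(T,1]:\mu(t)>L\},\qquad \mu_j^+=\theta_j\,\varphi(s_j-2).
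$$

**Lemma 3.** *For every $L>0$,*

$$
|\mathcal T(L)|\le\epsilon+\frac1B\sum_j\Delta_j\mathbf 1\{\mu_j^+>L\}.
$$

*Proof.* Define $s^*(t)\in[0,\sigma)$ by $\theta(t)\varphi(s^*(t))=L$, with $s^*(t)=0$ if $\theta(t)=0$. This threshold never decreases, and $\mu(t)>L$ exactly when $s(t)<s^*(t)$.

Consider $z=\min\{s,s^*\}\in[0,\sigma]$. Between arrivals, $z$ does not decrease, and on $\mathcal T(L)$ it grows at rate $B$. At an arrival, $z$ can decrease only if the request $j$ is served and $s_j-\Delta_j$ is below the current threshold. By (1), this forces $\mu_j^+>L$, and the decrease is at most $\Delta_j$. Hence

$$
B\,|\mathcal T(L)|\le\sigma+\sum_j\Delta_j\mathbf 1\{\mu_j^+>L\},
$$

and $\sigma=\epsilon B$. ∎

We next compare $\mu_j^+$ with $\mu_j$. Requests with $\theta_j=0$ have $\mu_j^+=0$ and can be ignored. For $s\ge4\kappa$,

$$
\Big(\frac s{s-2}\Big)^\kappa\le e^{4\kappa/s}\le1+\frac{8\kappa}s .
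$$

Also $1+\varphi(s)=\max\{1,(\sigma/s)^\kappa\}$, which implies $\sigma/s\le\sqrt{1+\varphi(s)}$. Writing $\beta_j=8\kappa/s_j$ and using $8\kappa/\sigma=240\epsilon$, we obtain

$$
\mu_j^+\le\mu_j+\beta_j(\mu_j+\theta_j),\qquad
\beta_j\le\min\Big\{2,\ 240\epsilon\sqrt{1+\mu_j/\theta_j}\Big\}. \tag{10}
$$

By (1), (2) and (3),

$$
\Delta_j\mu_j/B\le(1+\epsilon)\rho_j,\qquad \sum_j\Delta_j/B\le1,\qquad \theta_j\le W+Q .
$$

Recall also that $\rho\le W$. Integrating Lemma 3 over all $L$ gives

$$
\int_0^\infty\big(|\mathcal T(L)|-\epsilon\big)_+\,dL\le\frac1B\sum_j\Delta_j(3\mu_j+2\theta_j)\le6(W+Q). \tag{11}
$$

Integrating it over $0<L<4Q$ gives

$$
\begin{aligned}
\int_T^1\min\{\mu(t),4Q\}\,dt
&\le4\epsilon Q+\frac1B\sum_j\Delta_j\min\{\mu_j^+,4Q\}\\
&\le4\epsilon Q+(1+\epsilon)\rho+\frac1B\sum_{j:\,\mu_j<4Q}\Delta_j\beta_j(\mu_j+\theta_j).
\end{aligned}
$$

We split the last sum in two.

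*Terms with $\mu_j\le\theta_j$.* Here $\beta_j\le340\epsilon$ by (10). These terms contribute at most $680\epsilon(W+Q)$.

*Terms with $\theta_j<\mu_j<4Q$.* Here $\Delta_j(\mu_j+\theta_j)/B\le3\rho_j$ and $\rho_j\le4Q/B\le4\epsilon^2Q$. Let $w_j\le\theta_j$ be the value collected before $j$. Every $z\in(w_j,w_j+\rho_j]$ satisfies $z\le5\max\{w_j,\epsilon^2Q\}$. For such $z$, (10) gives

$$
\beta_j\le\min\Big\{2,\ 240\epsilon\sqrt{8Q/\theta_j}\Big\}
\le680\epsilon\sqrt{\frac{Q}{\max\{w_j,\epsilon^2Q\}}}
\le680\epsilon\sqrt{5Q/z}.
$$

Since $\rho_j\le v_j$, the intervals $(w_j,w_j+\rho_j]$ are disjoint subsets of $[0,W]$. These terms therefore contribute at most

$$
2040\,\epsilon\int_0^W\sqrt{5Q/z}\,dz=O(\epsilon)\sqrt{QW}.
$$

Combining the two cases,

$$
\int_T^1\min\{\mu(t),4Q\}\,dt\le\rho+O(\epsilon)(Q+W). \tag{12}
$$

### A.2 Proof of (7) and (8)

By Proposition 2, the left side of (7) equals

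$$
\mathbb E\int_T^1\frac{\zeta(t)}{1-t}\sum_{j\in J(t),\ j\text{ light}}d_j(t)\,dt .
$$

If $\mu(t)<4Q$, the integrand is at most $\mu(t)\zeta(t)Y(t)\le\mu(t)$, because $y(t)$ is a probability vector. If $\mu(t)\ge4Q$, then $d_j(t)=\epsilon Q\omega_j$ for light $j$, and the indicator in $\zeta$ bounds the integrand by $4Q$. Thus (7) follows from (12).

For a heavy request and $t>T$, write

$$
d_j(t)=\frac1B\int_0^{Bv_j^*}\mathbf 1\{t\in\mathcal T(L)\}\,dL .
$$

Call a point $t\in\mathcal T(L)$ *early* if $|\mathcal T(L)\cap[0,t)|<\epsilon$, and *late* otherwise. Both properties are determined by the arrivals before $t$. The early points have measure at most $\epsilon$, and the late points have measure $(|\mathcal T(L)|-\epsilon)_+$.

Fix $j$ and $L$. The true run agrees up to time $t_j$ with the run from which $j$ is withheld. In the latter run, the set of early points is independent of $t_j$. Hence $t_j$ is an early point of $\mathcal T(L)$ with probability at most $\epsilon$. Integrating over $L\le Bv_j^*$ and summing over heavy $j$, the early points contribute at most $\epsilon Q$ to (8).

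Heavy requests have $\omega_j=1$. So whenever $\zeta(t)>0$, at most $4(1-t)/\epsilon$ of them lie in $J(t)$. By Proposition 2 and (11), the late points contribute at most

$$
\frac4{\epsilon B}\,\mathbb E\int_0^\infty\big(|\mathcal T(L)|-\epsilon\big)_+\,dL\le24\epsilon(Q+\mathbb EW),
$$

where we used $1/(\epsilon B)\le\epsilon$. This proves (8).

### A.3 Proof of (9)

Condition on $t_j=t$, put $q=1-t$, and suppose $q\ge\epsilon$. Every other regular request lies in $J(t)$ independently with probability $q$.

The indicator in $\zeta(t)$ vanishes only if the weights $\omega$ of these other requests sum to more than $4q/\epsilon-1\ge3q/\epsilon$. Their sum has mean at most $q/\epsilon$. By Proposition 1 with $\xi=1$ and Markov's inequality, this has probability at most $e^{(e-4)q/\epsilon}\le e^{-q/\epsilon}$.

Next let $X_i$ be the total reference consumption of resource $i$ by the other requests in $J(t)$, so that $\mathbb EX_i\le q(B+1)$. Take $\xi=\epsilon/\sqrt q\le1$. Proposition 1, Jensen's inequality and $e^\xi-1\le\xi+\xi^2$ give

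$$
\mathbb E\max\{qB,X_1,\dots,X_m\}\le\frac{\ln(m+1)}\xi+(1+\xi)\,q(B+1).
$$

Request $j$ itself adds at most 1 to this maximum. Divide by $qB$, and use $\ln(m+1)\le\ell$ and $\ell/(qB)=\xi^2$. This yields

$$
\mathbb E\max\{1,Y(t)\}\le\xi+(1+\xi)(1+1/B)+\xi^2\le1+5\xi .
$$

Since $1-1/z\le z-1$ for $z\ge1$, the conditional mean of $1-\zeta(t)$ is at most $e^{-q/\epsilon}+5\epsilon/\sqrt q$. For $q<\epsilon$ we use $1-\zeta(t)\le1$. Therefore

$$
\mathbb E\,[1-\zeta(t_j)]\le\epsilon+\int_\epsilon^1\Big(e^{-q/\epsilon}+\frac{5\epsilon}{\sqrt q}\Big)dq\le12\epsilon. \qquad ∎
$$
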